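\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ex}{\mathbb E}
\newcommand{\prob}[1]{\textsc{#1}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\sdp}{sdp}
\DeclareMathOperator{\diag}{diag}

\title{Optimal Approximation of Constraint Satisfaction\\ in Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every maximum constraint satisfaction problem can be approximated in logarithmic space as well as its basic semidefinite relaxation allows. For each finite constraint language and each fixed $\epsilon>0$, we give a deterministic algorithm which uses $O(\log n)$ bits of space and achieves the ratio $\rho-\epsilon$, where $\rho$ is the integrality ratio of the relaxation. By a theorem of Raghavendra and the recently announced proof of the Unique Games Conjecture, no polynomial-time algorithm achieves $\rho+\epsilon$ unless $\mathsf P=\mathsf{NP}$.

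For \prob{Max Cut} this gives the ratio $0.878$. To our knowledge, no constant above $1/2$ was known in logarithmic space, or even in simultaneous polynomial time and polylogarithmic space. We also obtain $0.940$ for \prob{Max 2-SAT}, $0.874$ for \prob{Max DiCut} and $7/8-\epsilon$ for \prob{Max 3-SAT}.

Our algorithms carry the staggered greedy method of Biswas, Raman and Saurabh over to semidefinite programming, in a form where each of the $O(\log n)$ rounds costs only a constant number of bits.

\medskip\noindent\textbf{Keywords:} approximation $\cdot$ logspace $\cdot$ constraint satisfaction $\cdot$ maximum cut $\cdot$ semidefinite programming $\cdot$ read-only
\end{abstract}

\section{Introduction}
This paper asks how well \prob{Max Cut}, \prob{Max SAT} and other maximum constraint satisfaction problems (CSPs) can be approximated when the input is read-only and the working memory has $O(\log n)$ bits. The answer is that the memory restriction costs only an arbitrarily small constant in the approximation ratio.

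When memory is plentiful, the best ratios come from semidefinite programs (SDPs). Goemans and Williamson~\cite{GW95} obtained $0.878$ for \prob{Max Cut} in this way, and Raghavendra~\cite{Rag08} showed that one relaxation, the \emph{basic SDP}, is optimal for every CSP under the Unique Games Conjecture~\cite{Kho02}. Logarithmic-space algorithms have had to rely on weaker tools, chiefly random assignments. The difficulty is that an SDP solver keeps a large state and revises it many times. A state that cannot be stored must be recomputed, and every revision then adds a layer to the recursion.

\paragraph{Machine Model.} An algorithm has read-only access to an input of length $n$ and writes to an output stream that it cannot read. We count the bits of its working memory. All our algorithms are deterministic and use $O(\log n)$ bits, so they run in time $n^{O(1)}$. Hidden constants depend on the constraint language and on the fixed parameters in each statement, but not on the instance.

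\subsection*{Our Results}
\paragraph{General CSPs.} Let $\Gamma$ be a finite constraint language. Write $\sdp(I)$ for the value of the basic SDP on an instance $I$, $S_\Gamma$ for the integrality gap curve and $\rho_\Gamma$ for the integrality ratio (Section~\ref{ssct:csp}).
\begin{itemize}
\item For every fixed $\eps>0$, we compute in logarithmic space an assignment of value at least $S_\Gamma(\sdp(I)-\eps)-\eps$ (Theorem~\ref{thm:main}). Instances may have arbitrary degrees and weights. This yields the approximation ratio $\rho_\Gamma-\eps$ (Corollary~\ref{cor:ratio}).
\item Given the Unique Games Conjecture, these guarantees are optimal even for polynomial time, unless $\mathsf P=\mathsf{NP}$. Moreover, away from the curve $S_\Gamma$, every gap version of a CSP is either in $\mathsf L$ or $\mathsf{NP}$-hard (Corollary~\ref{cor:gap}).
\end{itemize}

\paragraph{\prob{Max Cut} and \prob{Max SAT}.} These are the problems of finding a cut of maximum weight, and an assignment satisfying clauses of maximum total weight.
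\begin{itemize}
\item We obtain the ratios $0.878$ for \prob{Max Cut}, $0.874$ for \prob{Max DiCut}, $0.940$ for \prob{Max 2-SAT} and $7/8-\eps$ for \prob{Max 3-SAT} (Corollary~\ref{cor:examples}).
\item For \prob{Max SAT} with clauses of unrestricted length, we again come within $\eps$ of the optimal polynomial-time ratio (Corollary~\ref{cor:sat}).
\end{itemize}

\paragraph{Remark.} The algorithms and their guarantees are unconditional. The Unique Games Conjecture, a proof of which was announced in September 2026~\cite{OAI-UGC}, enters only the statements of optimality.

\subsection*{Related Work}
Tantau~\cite{Tan07} studied the approximability of optimization problems in logarithmic space. Biswas, Raman and Saurabh~\cite{BRS} gave small-space algorithms for \prob{Hitting Set}, \prob{Dominating Set} and \prob{Independent Set}. They do not treat CSPs. Biswas and Raman~\cite{BR21} later obtained the ratio $\sqrt2/2$ for \prob{Max $r$-SAT} in $O(r\log n)$ bits, and observed that the algorithms based on linear and semidefinite programming seem harder to run even in sublinear space. For \prob{Max Cut}, a pairwise independent assignment gives $1/2$, and we know of no better constant in logarithmic space.

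The closest earlier result is due to Li and O'Donnell~\cite{LO17}, who approximate the value of the basic SDP in $\mathsf{NC}$. Simulating such an algorithm takes polylogarithmic space, with no polynomial bound on the time. The fast sequential solvers~\cite{AK16,Ste10,LP20} store at least linearly many numbers. Sivakumar~\cite{Siv02} derandomized SDP rounding by means of generators for logarithmic space, taking the SDP solution as given.

Other restricted models stop short of semidefinite programming. Yoshida~\cite{Yos11} showed that constant-time algorithms on bounded-degree instances achieve exactly the ratio of the basic \emph{linear} relaxation, which is $1/2$ for \prob{Max Cut}. A streaming algorithm that beats $1/2$ needs polynomial space or polynomially many passes~\cite{FMW25}. The announced equality $\mathsf L=\mathsf{BPL}$~\cite{OAI-L} does not by itself help, since we know of no earlier randomized logarithmic-space algorithm beating $1/2$, and we do not use it.

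\subsection*{Our Techniques}
We start from the \emph{staggered greedy} method of~\cite{BRS}. There, each round permanently deletes the elements that exceed a threshold. The instance left after a round is never stored: an oracle recomputes it from the previous one. Each oracle costs $O(\log n)$ bits, so $O(\log n)$ rounds cost $O(\log^2 n)$ bits.

In Section~\ref{sect:greedy} we apply this method to the rows of an SDP solution. We run the power method for $O(\log n)$ rounds and suppress the rows that have accumulated much weight. Instead of deleting a row outright, we charge it a price which never decreases. As with deletion, the process is irreversible, and this turns the final prices into a dual solution. Unlike deletion, a price is a polynomial in the data of the previous round. The register technique of Ben-Or and Cleve~\cite{BC92} then brings the cost of an oracle down to $O(1)$ bits.

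This procedure and its analysis (Theorem~\ref{thm:greedy}) are the new ingredient. The recurrence resembles primal--dual gradient dynamics~\cite{AHU58} on a factored SDP~\cite{BM03}, and Lemma~\ref{lem:product} is a discrete form of a classical logarithmic convexity argument~\cite{AN67}. The remaining steps adapt known ideas. Section~\ref{sect:layering} uses a constant number of steps of online gradient descent~\cite{Zin03} to solve the basic SDP with small average violation, a goal also pursued by Steurer~\cite{Ste10}. Section~\ref{sect:random} implements the rounding scheme of Raghavendra and Steurer~\cite{RS09} with the sketches of~\cite{AMS99}, and reduces degrees with expanders in the manner of~\cite{PY91,Tre01}. We include proofs of the versions we need.

\section{Preliminaries}
\paragraph{Notation.} We write $[q]=\{1,\dots,q\}$. For matrices, $\ip AB=\sum_{i,j}A_{ij}B_{ij}$, $\|A\|$ is the spectral norm, $|A|_1$ is the sum of the absolute values of the entries, and $A\succeq B$ means that $A-B$ is positive semidefinite. The all-ones vector is $\one$. A \emph{dyadic} number is an integer divided by a power of two, written in binary. To \emph{enumerate} an object is to write it to the output stream.

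\paragraph{Known Results.} The first proposition is the standard recomputation principle. Theorems~1 and~2 of~\cite{BRS} are versions of it for layers of deletions.

\begin{proposition}\label{prop:compose}
A composition of a constant number of functions, each computable in logarithmic space, is computable in logarithmic space.
\end{proposition}

\begin{proposition}[Chiu et al.~\cite{CDL01}, Hesse et al.~\cite{HAB02}]\label{prop:arith}
Sums and products of lists of binary integers, and integer quotients, are computable in logarithmic space. So is the binary expansion of an integer $0\le z<p_1\cdots p_s$, given its residues modulo distinct primes $p_1,\dots,p_s$ of $O(\log n)$ bits each.
\end{proposition}

We use these without further comment to multiply matrices and to compare rational numbers.

\subsection{Constraint satisfaction and the basic SDP}\label{ssct:csp}
Fix $q,k\ge2$. A \emph{constraint language} $\Gamma$ is a finite set of functions $P\colon[q]^r\to[0,1]\cap\mathbb Q$ with $1\le r\le k$, none identically zero. An \emph{instance} $I$ is a nonempty list of constraints with positive integer weights. A constraint $C$ applies some $P_C\in\Gamma$ to a tuple of distinct variables, its \emph{scope}. (Repeated variables can be modelled by enlarging $\Gamma$.) The variables of $I$ are those that occur in a scope, and the \emph{degree} of $I$ is the largest number of constraints containing one variable. We write $\Ex_C$ for the weighted average over the constraints. An assignment $x$ has value $\val_I(x)=\Ex_C P_C(x)$, and $\opt(I)$ is the largest value.

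For a distribution $\mu$ on assignments to a scope, let $M(\mu)$ be the matrix with entries
\[
 M(\mu)_{(u,a),(v,c)}=\Pr_{x\sim\mu}[x_u=a\text{ and }x_v=c],
\]
where $u,v$ range over the scope and $a,c\in[q]$. We write $M(x)$ when $\mu$ is concentrated on $x$. If $X$ is indexed by all variable--label pairs, $X_C$ denotes its principal submatrix on the scope of $C$.

A solution of the \emph{basic SDP}~\cite{Rag08,RS09} consists of a unit vector $b_0$, vectors $b_{v,a}$ with Gram matrix $X$, and a distribution $\mu_C$ on assignments to each scope, such that for all $C$,
\[
 X_C=M(\mu_C),\qquad \ip{b_0}{b_{v,a}}=\Pr_{x\sim\mu_C}[x_v=a]\quad(v\text{ in the scope of }C,\ a\in[q]).
\]
Its value is $\Ex_C\Ex_{\mu_C}P_C$, and $\sdp(I)\ge\opt(I)$ is the largest value. With $J$ ranging over all instances, put
\[
 S_\Gamma(c)=\inf\{\opt(J):\sdp(J)\ge c\},\qquad \rho_\Gamma=\inf_J\frac{\opt(J)}{\sdp(J)}.
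\]
The function $S_\Gamma$ is nondecreasing, and $S_\Gamma(c)\ge\rho_\Gamma c$.

\begin{proposition}[Raghavendra~\cite{Rag08}]\label{prop:hard}
Assume the Unique Games Conjecture. For every instance $J$ over $\Gamma$ and every $\delta>0$, it is $\mathsf{NP}$-hard to distinguish instances $I$ over $\Gamma$ with $\opt(I)\ge\sdp(J)-\delta$ from those with $\opt(I)\le\opt(J)+\delta$.
\end{proposition}

\subsection{Presenting rounds of arithmetic using oracles}
Proposition~\ref{prop:compose} allows only a constant number of layers. When the layers are arithmetic, logarithmically many are affordable. This is a known consequence of~\cite{BC92} and Proposition~\ref{prop:arith}, and we recall the proof.

\begin{lemma}\label{lem:circuit}
Given a description of length $n$ of a circuit of depth $O(\log n)$, with dyadic inputs and addition and multiplication gates of fan-in two, the exact values of all gates can be enumerated in $O(\log n)$ bits of space.
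\end{lemma}
\begin{proof}
Fix an odd prime $p$ of $O(\log n)$ bits and keep three registers $R_1,R_2,R_3$ modulo $p$. For a gate $g$, distinct indices $a,b$ and a sign $\sigma$, we implement the instruction $R_a\gets R_a+\sigma gR_b$, leaving the other registers unchanged. An input gate is handled directly, and a sum by two recursive calls. For a product $g=g_1g_2$, let $c$ be the third index and make the four calls
\[
 R_c\gets R_c+g_2R_b,\quad R_a\gets R_a+\sigma g_1R_c,\quad
 R_c\gets R_c-g_2R_b,\quad R_a\gets R_a-\sigma g_1R_c .
\]
A stack frame holds only $a,b,\sigma$ and the number of the current call. The current gate is recovered by following the stack from the initial gate. Starting from $(R_1,R_2,R_3)=(0,1,0)$, we thus obtain any gate's value modulo $p$ in $O(\log n)$ bits.

If the depth is $h$, induction shows that each value $g$ is a multiple of $2^{-s}$ with $|g|\le2^s$, where $s=n2^h=n^{O(1)}$. The integer $2^sg+2^{2s}$ is therefore determined by its residues modulo the first $2s+1$ odd primes, and Proposition~\ref{prop:arith} recovers it.
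\end{proof}

\subsection{Hash families and expanders}
\begin{proposition}[Wegman and Carter~\cite{WC81}]\label{prop:hash}
Fix $t$ and $\ell$. There is a family of functions $[n]\to\{0,1\}^\ell$, indexed by seeds of $O(\log n)$ bits and computable in logarithmic space, such that the values of a random member are uniform and $t$-wise independent.
\end{proposition}

The next proposition follows by taking a constant power of the Margulis graphs on $\mathbb Z_s\times\mathbb Z_s$.

\begin{proposition}[Gabber and Galil~\cite{GG81}; see~{\cite[Section 8]{HLW06}}]\label{prop:expander}
For every $\gamma>0$ there is a $D$ with the following property. For each $s\ge1$ one can enumerate, in $O(\log(2s))$ bits of space, an undirected $D$-regular multigraph on $s^2$ vertices whose random walk matrix $H$ satisfies $\|Hf\|\le\gamma\|f\|$ for all $f\perp\one$.
\end{proposition}

\section{A Staggered Greedy Heuristic for Semidefinite Programs}\label{sect:greedy}
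In this section we maximize a sparse linear function over positive semidefinite matrices with bounded diagonal. The output may have a larger diagonal than the matrices it competes against. Section~\ref{sect:layering} shows that this weak guarantee is enough.

\begin{theorem}\label{thm:greedy}
Fix $d\ge1$ and $\eps\in\{4^{-1},4^{-2},\dots\}$. Let $W$ be a symmetric dyadic $N\times N$ matrix in which each row has at most $d$ nonzero entries, with absolute values summing to at most $1$. Given $W$, Algorithm~\ref{alg:greedy} enumerates a dyadic matrix $B$ such that $Z=BB\T$ satisfies
\begin{enumerate}
\item $Z_{ii}\le2/\eps$ for all $i$, and
\item $\ip WZ\ge\ip WX-3\eps N$ for every $X\succeq0$ whose diagonal entries are at most $1$.
\end{enumerate}
It can be carried out in $n^{O(1)}$ time and $O(\log n)$ bits of space.
\end{theorem}

\begin{algorithm}[ht]
\KwIn{$W$, as in Theorem~\ref{thm:greedy}}
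\KwOut{a matrix $B$ with $N$ rows}
$\eta\gets\eps^2/128$, \quad $T\gets\lceil\log_2(3N/\eps)\rceil/(\eta\eps)$\;
$V_0\gets\eps\cdot\Id$, \quad $\lambda_i(0)\gets0$ for all $i\in[N]$\;
\For{$t=0,\dots,T-1$}{
 $K_t\gets\Id+\eta(W-\Lambda_t)$, where $\Lambda_t=\diag(\lambda_1(t),\dots,\lambda_N(t))$\;
 $V_{t+1}\gets K_tV_t$\;
 $\lambda_i(t+1)\gets\lambda_i(t)+\eta\|v_i(t)\|^2$ for all $i$, where $v_i(t)$ is row $i$ of $V_t$\;
}
\Return{$B=(\sqrt\eps/16)\,[\,V_0\mid V_1\mid\cdots\mid V_{T-1}\,]$}
\caption{StaggeredSDP: the power method with rising prices}\label{alg:greedy}
\end{algorithm}

We call $\lambda_i(t)$ the \emph{price} of row $i$. Prices never fall, so the matrices $K_t$ decrease. The next lemma says that a direction which still grows under the last of them forces their whole product to be large, even though they need not commute.

\begin{lemma}\label{lem:product}
If $K_0\succeq K_1\succeq\dots\succeq K_{T-1}\succeq0$ are symmetric, then $\|K_{T-1}\cdots K_0\|\ge\|K_{T-1}\|^T$.
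\end{lemma}
\begin{proof}
Let $\theta=\|K_{T-1}\|$, which we may assume is positive. Call a nonzero vector $u$ \emph{$t$-good} if $u\T K_tu\ge\theta\|u\|^2$. For such a vector put $a_j=u\T K_t^ju$. Since $K_t\succeq0$, the Cauchy--Schwarz inequality gives $a_1^2\le a_0a_2$ and $a_2^2\le a_1a_3$. Hence
\[
 a_3/a_2\ \ge\ a_2/a_1\ \ge\ a_1/a_0\ \ge\ \theta .
\]
Thus $K_tu$ is $t$-good and $\|K_tu\|\ge\theta\|u\|$. If $t\ge1$, then $K_tu$ is also $(t-1)$-good, because $K_{t-1}\succeq K_t$.

Start with a top unit eigenvector $u$ of $K_{T-1}$ and apply $K_{T-1},\dots,K_0$ in that order. This gives $\|K_0\cdots K_{T-1}u\|\ge\theta^T$. The product in the statement is the transpose of $K_0\cdots K_{T-1}$, so it has the same norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:greedy}]
Put $X_t=V_tV_t\T$ and $Y_\tau=\eta\sum_{t<\tau}X_t$. Then $Y_\tau\succeq0$, its diagonal entries are the prices $\lambda_i(\tau)$, and $Z=Y_T/(2\eps)$. Write $v_i(t+1)=v_i(t)+\eta g_i(t)$, where
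\[
 g_i(t)=\sum_jW_{ij}v_j(t)-\lambda_i(t)v_i(t).
\]
The changes in one round are
\begin{align*}
 \|v_i(t+1)\|^2-\|v_i(t)\|^2&=2\eta\sum_jW_{ij}X_t(i,j)-2\eta\lambda_i(t)\|v_i(t)\|^2+\eta^2\|g_i(t)\|^2,\\
 \lambda_i(t+1)^2-\lambda_i(t)^2&=2\eta\lambda_i(t)\|v_i(t)\|^2+\eta^2\|v_i(t)\|^4 .
\end{align*}
Adding the two lines and summing over $t<\tau$, we get
\begin{equation}\label{eq:energy}
 \|v_i(\tau)\|^2+\lambda_i(\tau)^2=\eps^2+2\sum_jW_{ij}Y_\tau(i,j)+r_i(\tau),
\end{equation}
where $r_i(\tau)=\eta^2\sum_{t<\tau}\bigl(\|g_i(t)\|^2+\|v_i(t)\|^4\bigr)$.

\begin{claim}\label{clm:bounded}
For all $i$ and all $\tau\le T$, we have $\|v_i(\tau)\|^2+\lambda_i(\tau)^2\le9$ and $r_i(\tau)\le\eps^2$.
\end{claim}
This holds for $\tau=0$. Suppose it holds for all $t<\tau$, and let $\lambda^*=\max_j\lambda_j(\tau)$. For $t<\tau$, the Cauchy--Schwarz inequality and $\sum_j|W_{ij}|\le1$ give
\[
 \|g_i(t)\|^2\le2\sum_j|W_{ij}|\,\|v_j(t)\|^2+18\|v_i(t)\|^2,\qquad \|v_i(t)\|^4\le9\|v_i(t)\|^2 .
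\]
Since $\eta\sum_{t<\tau}\|v_j(t)\|^2=\lambda_j(\tau)\le\lambda^*$ for every $j$, it follows that $r_i(\tau)\le29\eta\lambda^*\le\lambda^*/2$. Also $|Y_\tau(i,j)|\le\lambda^*$, because $Y_\tau\succeq0$. So \eqref{eq:energy} gives, for every $i$,
\[
 \|v_i(\tau)\|^2+\lambda_i(\tau)^2\le1+\tfrac52\lambda^* .
\]
Taking an index $i$ of largest price, we get $(\lambda^*)^2\le1+\frac52\lambda^*$, and so $\lambda^*<3$. The right side above is therefore less than $9$, and $r_i(\tau)\le87\eta\le\eps^2$. This completes the induction.

\begin{claim}\label{clm:dual}
The final prices satisfy $W\preceq\Lambda_T+\eps\,\Id$.
\end{claim}
We have $\|W\|\le1$, and all prices are at most $3$, so each $K_t$ is positive semidefinite. The $K_t$ decrease, and $V_T=\eps K_{T-1}\cdots K_0$. By Claim~\ref{clm:bounded}, $V_T$ has Frobenius norm at most $3\sqrt N$. Lemma~\ref{lem:product} now gives
\[
 \|K_{T-1}\|^T\le3\sqrt N/\eps\le2^{\eta\eps T}\le(1+\eta\eps)^T .
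\]
Hence $K_{T-1}\preceq(1+\eta\eps)\Id$, that is, $W\preceq\Lambda_{T-1}+\eps\,\Id\preceq\Lambda_T+\eps\,\Id$.

\begin{claim}
The matrix $Z$ has the two stated properties.
\end{claim}
The first holds because $Z_{ii}=\lambda_i(T)/(2\eps)\le3/(2\eps)$. For the second, sum \eqref{eq:energy} over $i$ at $\tau=T$ to get
\[
 \sum_i\lambda_i(T)^2\le2\ip W{Y_T}+2\eps^2N .
\]
Let $X\succeq0$ have diagonal entries at most $1$. By Claim~\ref{clm:dual} and the inequality $\lambda\le\lambda^2/(4\eps)+\eps$,
\[
 \ip WX\le\sum_i\lambda_i(T)+\eps N\le\frac1{4\eps}\sum_i\lambda_i(T)^2+2\eps N\le\ip WZ+\tfrac52\eps N .
\]

\begin{claim}
The matrix $B$ can be enumerated in $O(\log n)$ bits of space.
\end{claim}
Evaluating $\|v_i(t)\|^2$ from $V_t$ would need a sum of $N$ terms in every round. We avoid this by maintaining $X_t$ separately, starting from $X_0=\eps^2\Id$:
\[
 V_{t+1}=K_tV_t,\qquad X_{t+1}=K_tX_tK_t,\qquad\lambda_i(t+1)=\lambda_i(t)+\eta X_t(i,i).
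\]
Each row and column of $K_t$ is zero outside at most $d+1$ positions, which are determined by $W$. So every quantity of round $t+1$ is a formula of constant size in the quantities of round $t$ and the entries of $W$. Together the rounds form an arithmetic circuit of size $O(TN^2)$ and depth $O(T)=O(\log n)$, whose description can be enumerated in logarithmic space. Lemma~\ref{lem:circuit} and Proposition~\ref{prop:compose} finish the proof.
\end{proof}

\section{Solving the Basic SDP by Layering}\label{sect:layering}
We now stack a constant number of applications of Theorem~\ref{thm:greedy} to find an almost feasible solution of the basic SDP. We leave out the vector $b_0$, which interacts with every variable and would destroy sparsity. Section~\ref{ssct:repair} shows that it can be restored.

\subsection{Almost feasible solutions for instances of bounded degree}
\begin{lemma}\label{lem:solve}
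Fix $\Gamma$, $d$ and $0<\alpha\le1$. There is a constant $G$ for which the following holds. Given an unweighted instance $I$ of degree at most $d$, one can enumerate in $O(\log n)$ bits of space dyadic vectors $b_{v,a}$ with $\|b_{v,a}\|^2\le G$, whose Gram matrix $X$ satisfies
\[
 \Ex_C\Ex_{\mu_C}P_C\ge\sdp(I)-\alpha\qquad\text{and}\qquad\Ex_C|X_C-M(\mu_C)|_1\le\alpha
\]
for some distributions $\mu_C$.
\end{lemma}
\begin{proof}
Let $I$ have $m$ constraints and $N\le kqm$ variable--label pairs. Choose constants in the following order:
\begin{itemize}
\item powers of two $L\ge2/\alpha$ and $A\ge Ldkq$;
\item $\eps\in\{4^{-1},4^{-2},\dots\}$ with $3\eps Akq\le\alpha/2$, and $G=1+2/\eps$;
\item a power of four $R$ with $(kq)^2(L^2+G^2)/\sqrt R\le\alpha$, and $\theta=1/\sqrt R$.
\end{itemize}
For each constraint $C$ we maintain a symmetric matrix $y_C$, indexed like $X_C$, with entries in $[-L,L]$. Initially $y^1_C=0$. Stage $j=1,\dots,R$ has three steps.
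\begin{enumerate}
\item Pad each $y^j_C$ with zeros to size $N\times N$, and let $W^j=-\frac1A\sum_Cy^j_C$. Each row of $W^j$ has at most $dkq$ nonzero entries, with absolute sum at most $1$. Apply Theorem~\ref{thm:greedy} to get $B^j$ and $Z^j=B^j(B^j)\T$.
\item For each $C$, let $x^j_C$ be the first assignment $x$ to its scope that maximizes $P_C(x)+\ip{y^j_C}{M(x)}$.
\item Let $g^j_C=Z^j_C-M(x^j_C)$. Obtain $y^{j+1}_C$ by clipping each entry of $y^j_C+\theta g^j_C$ to $[-L,L]$.
\end{enumerate}
The output vectors are the rows of $\theta[\,B^1\mid\cdots\mid B^R\,]$. Their Gram matrix is $X=\frac1R\sum_jZ^j$, so their squared lengths are at most $G$. Let $\mu_C$ be the uniform distribution on the list $x^1_C,\dots,x^R_C$. Then $X_C-M(\mu_C)=\frac1R\sum_jg^j_C$.

\begin{claim}\label{clm:stage}
For each $j$, we have $\Ex_C\bigl[P_C(x^j_C)-\ip{y^j_C}{g^j_C}\bigr]\ge\sdp(I)-\alpha/2$.
\end{claim}
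Take an optimal solution of the basic SDP, with Gram matrix $X^*$ and distributions $\mu^*_C$. The diagonal entries of $X^*$ are probabilities, so Theorem~\ref{thm:greedy} gives
\[
 \Ex_C\ip{y^j_C}{Z^j_C}\le\Ex_C\ip{y^j_C}{X^*_C}+3\eps AN/m\le\Ex_C\ip{y^j_C}{M(\mu^*_C)}+\alpha/2 .
\]
By the choice of $x^j_C$,
\[
 P_C(x^j_C)+\ip{y^j_C}{M(x^j_C)}\ge\Ex_{\mu^*_C}P_C+\ip{y^j_C}{M(\mu^*_C)} .
\]
Average this over $C$ and subtract the previous inequality.

\begin{claim}\label{clm:regret}
For each $C$, we have $L\,|X_C-M(\mu_C)|_1\le\frac1R\sum_j\ip{y^j_C}{g^j_C}+\alpha/2$.
\end{claim}
Fix one matrix position, and write $y^j$ and $g^j$ for the entries of $y^j_C$ and $g^j_C$ there. Note that $|g^j|\le G$. For $z\in\{-L,L\}$, clipping does not increase the distance to $z$, so
\[
 (y^{j+1}-z)^2\le(y^j-z)^2+2\theta g^j(y^j-z)+\theta^2G^2 .
\]
Summing over $j$ and dividing by $2\theta R$ yields
\[
 \frac zR\sum_jg^j\le\frac1R\sum_jy^jg^j+\frac{L^2+G^2}{2\sqrt R}.
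\]
Give $z$ the sign of $\sum_jg^j$, and add these inequalities over the at most $(kq)^2$ positions. This proves the claim.

\medskip
Averaging Claim~\ref{clm:stage} over $j$ and applying Claim~\ref{clm:regret}, we obtain
\[
 \Ex_C\Ex_{\mu_C}P_C-L\,\Ex_C|X_C-M(\mu_C)|_1\ge\sdp(I)-\alpha .
\]
The first required inequality is immediate. Since payoffs lie in $[0,1]$, we also get $\Ex_C|X_C-M(\mu_C)|_1\le2/L\le\alpha$.

It remains to bound the space. All matrices involved are dyadic. Each stage is a logarithmic-space function of $I$ and the data produced by the earlier stages, and $R$ is a constant. So Proposition~\ref{prop:compose} applies.
\end{proof}

\subsection{Repairing almost feasible solutions}\label{ssct:repair}
The next lemma is a variant of the robustness theorem of Raghavendra and Steurer~\cite{RS09} in which no vector $b_0$ is supplied. It is used only in the analysis.

\begin{lemma}\label{lem:repair}
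There is a constant $K=K(q,k)\ge1$ with the following property. Let $J$ be an instance, $X\succeq0$ a matrix indexed by its variable--label pairs, and $\beta>0$. Let $\mu_C$ be distributions such that, for every $C$, all entries of $X_C-M(\mu_C)$ have absolute value at most $\beta$. Then $\sdp(J)\ge\Ex_C\Ex_{\mu_C}P_C-K\beta$.
\end{lemma}
\begin{proof}
Put $\gamma=K_0\beta$ and $K=2K_0$, for a sufficiently large $K_0=K_0(q,k)\ge1$. We may assume $\gamma\le1$, as otherwise the statement is trivial. Below, $O(\beta)$ is an entrywise bound whose constant depends on $q$ and $k$ but not on $K_0$. The subscript $uv$ denotes the $q\times q$ block belonging to the variables $u$ and $v$.

For each variable $v$, let $p_v\in\mathbb R^q$ be its marginal distribution in some fixed constraint containing it. Comparing both with the diagonal of $X_{vv}$ shows that its marginal in any other constraint is $p_v+O(\beta)$. Define
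\[
 Q_v=\Id-p_v\one\T,\qquad\Sigma_{uv}=Q_uX_{uv}Q_v\T .
\]
The block matrix $\Sigma$ is positive semidefinite. Since $\one\T Q_v=0$, each of its blocks has zero row and column sums. Let $e_a$ be the $a$th unit vector, so that $Q_ve_a=e_a-p_v$. For $u,v$ in the scope of $C$, possibly equal, we then have
\begin{equation}\label{eq:cov}
 \Sigma_{uv}=\Ex_{x\sim\mu_C}\bigl[(e_{x_u}-p_u)(e_{x_v}-p_v)\T\bigr]+O(\beta)=M(\mu_C)_{uv}-p_up_v\T+O(\beta).
\end{equation}

Let $w=\one/q$ and $p'_v=(1-\gamma)p_v+\gamma w$. Define a symmetric matrix $X'$ with one additional index $0$ by
\begin{gather*}
 X'_{00}=1,\qquad X'_{v0}=p'_v,\qquad X'_{vv}=\diag(p'_v),\\
 X'_{uv}=(1-\gamma)(p_up_v\T+\Sigma_{uv})+\gamma ww\T\qquad(u\ne v).
\end{gather*}

\begin{claim}
The matrix $X'$ is positive semidefinite.
\end{claim}
Let $\hat p$ have entry $1$ at index $0$ and block $p_v$ at each $v$. Let $\hat w$ have entry $1$ at index $0$ and block $w$ at each $v$. Then $X'$ is the sum of $(1-\gamma)\hat p\hat p\T+\gamma\hat w\hat w\T$, the matrix $(1-\gamma)\Sigma$, and the block-diagonal matrix with blocks
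\[
 N_v=(1-\gamma)\bigl(\diag(p_v)-p_vp_v\T-\Sigma_{vv}\bigr)+\gamma\bigl(\diag(w)-ww\T\bigr),
\]
the last two padded with zeros at index $0$. We have $N_v\one=0$. The first term of $N_v$ is $O(\beta)$ by \eqref{eq:cov}, and the second acts as $\gamma/q$ times the identity on $\one^\perp$. So $N_v\succeq0$ when $K_0$ is large enough.

\begin{claim}
Each constraint $C$ has a distribution $\mu'_C$ with marginals $p'_v$ such that $M(\mu'_C)=X'_C$ and $\Ex_{\mu'_C}P_C\ge\Ex_{\mu_C}P_C-2\gamma$.
\end{claim}
Let $C$ have arity $r$, and let $\nu$ be the mixture of $\mu_C$ and the uniform distribution with weights $1-\gamma$ and $\gamma$. Let $\delta_v$ be $p'_v$ minus the marginal of $v$ under $\nu$. For distinct $u,v$ in the scope, let $\Delta_{uv}=X'_{uv}-M(\nu)_{uv}$. Both $\delta_v$ and $\Delta_{uv}$ are $O(\beta)$, the latter by \eqref{eq:cov}. The entries of $\delta_v$ sum to zero, and $\Delta_{uv}$ has row sums $\delta_u$ and column sums $\delta_v$. Hence the matrix
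\[
 F_{uv}(a,c)=\Delta_{uv}(a,c)-\bigl(\delta_u(a)+\delta_v(c)\bigr)/q
\]
has zero row and column sums. With $u$ and $v$ ranging over the scope, put
\[
 f(x)=q^{1-r}\sum_v\delta_v(x_v)+q^{2-r}\sum_{u<v}F_{uv}(x_u,x_v).
\]
Summing out coordinates shows that $f$ has total mass zero, marginal $\delta_v$ at $v$, and marginal $\Delta_{uv}$ at $(u,v)$. For large enough $K_0$ we have $|f(x)|\le\gamma q^{-k}\le\nu(x)$ for all $x$. So $\mu'_C=\nu+f$ is a distribution with the required marginals. Passing from $\mu_C$ to $\nu$, and from $\nu$ to $\mu'_C$, each lowers the expected payoff by at most $\gamma$.

\medskip
By the two claims, $X'$ is the Gram matrix of a feasible solution of value at least $\Ex_C\Ex_{\mu_C}P_C-2\gamma$.
\end{proof}

\section{Randomization}\label{sect:random}
Two steps remain: rounding the vectors, and removing the bound on the degree. Each is a randomized procedure that needs only bounded independence, so we can try all its seeds.

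\subsection{Rounding on instances of bounded degree}
Following~\cite{RS09}, we project the vectors to constant dimension and merge variables whose vectors nearly agree. The merged instance has a constant number of variables.

\begin{lemma}\label{lem:round}
Fix $\Gamma$, $d$ and $0<\eps\le1$. Given an unweighted instance $I$ of degree at most $d$, one can enumerate an assignment of value at least $S_\Gamma(\sdp(I)-\eps)-\eps$ in $O(\log n)$ bits of space.
\end{lemma}
\begin{proof}
Let $\tau=\eps/8$ and $\beta=\eps/(6K)$, with $K$ from Lemma~\ref{lem:repair}. Apply Lemma~\ref{lem:solve} with $\alpha=\tau\beta$ to obtain $G$, the vectors $b_{v,a}$ and the distributions $\mu_C$. Choose a power of four $r\ge2(kq)^2G^2/(\tau\beta^2)$, a power of two $t\ge k^2/\tau$, and a power $\zeta$ of $1/2$ with $\zeta\sqrt r\le\beta/4$.

A \emph{seed} specifies a pairwise independent colouring $\chi$ of the variables with $t$ colours, and $r$ sign vectors $\sigma_1,\dots,\sigma_r$, each with $4$-wise independent uniform entries. These $r+1$ objects are drawn independently from the families of Proposition~\ref{prop:hash}. Put
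\[
 \tilde b_{v,a}=r^{-1/2}\bigl(\ip{\sigma_1}{b_{v,a}},\dots,\ip{\sigma_r}{b_{v,a}}\bigr).
\]
Obtain $\hat b_{v,a}$ by clipping each coordinate of $\tilde b_{v,a}$ to $[-2,2]$ and rounding it towards zero to a multiple of $\zeta$. The \emph{type} of $v$ is $(\chi(v),\hat b_{v,1},\dots,\hat b_{v,q})$. The number of possible types is a constant.

The algorithm runs through all seeds and all maps from types to $[q]$. Each such pair defines an assignment for $I$, and the algorithm outputs the best one. It stores two pairs and their values, and recomputes types when needed, so it uses $O(\log n)$ bits.

For the analysis, call a constraint $C$ \emph{good} for a seed if
\begin{enumerate}
\item $|X_C-M(\mu_C)|_1\le\beta$,
\item its variables have distinct colours, and
\item $|\ip{\tilde b_{u,a}}{\tilde b_{v,c}}-\ip{b_{u,a}}{b_{v,c}}|\le\beta$ for all $u,v$ in its scope and all $a,c\in[q]$.
\end{enumerate}
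By Markov's inequality, the first condition fails for at most a $\tau$ fraction of the constraints. For each $C$, the second fails with probability at most $k^2/t\le\tau$. For any vectors $b,b'$, the product $\ip{\sigma_i}b\ip{\sigma_i}{b'}$ has mean $\ip b{b'}$ and variance at most $2\|b\|^2\|b'\|^2$. By Chebyshev's inequality and a union bound, the third condition therefore fails with probability at most $2(kq)^2G^2/(r\beta^2)\le\tau$. Fix a seed for which at least a $1-3\tau$ fraction of the constraints are good.

Let $J$ be the instance obtained by keeping the good constraints and replacing each variable by its type. By the second condition, its scopes consist of distinct variables. If $v$ lies in a good constraint, then $\|\tilde b_{v,a}\|^2\le1+2\beta\le4$. So no clipping occurs, $\|\hat b_{v,a}\|\le2$ and $\|\hat b_{v,a}-\tilde b_{v,a}\|\le\beta/4$. Rounding thus changes each inner product within a good constraint by at most $\beta$.

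The vectors $\hat b_{v,a}$ depend only on the type of $v$, so they are vectors for $J$. On each constraint of $J$, their Gram matrix is entrywise within $3\beta$ of $M(\mu_C)$. The average of $\Ex_{\mu_C}P_C$ over the good constraints is at least $\sdp(I)-\alpha-3\tau$. By Lemma~\ref{lem:repair},
\[
 \sdp(J)\ge\sdp(I)-\alpha-3\tau-3K\beta\ge\sdp(I)-\eps .
\]
Hence $\opt(J)\ge S_\Gamma(\sdp(I)-\eps)$. An optimal assignment for $J$, extended arbitrarily to the other types, is among the maps that the algorithm tries. Its value on $I$ is at least $(1-3\tau)\opt(J)\ge\opt(J)-\eps$.
\end{proof}

\subsection{Instances of arbitrary degree}
\begin{lemma}\label{lem:degree}
Fix $\Gamma$ and a rational $0<\delta\le1$. There is a constant $d$ such that the following can be done in $O(\log n)$ bits of space.
\begin{enumerate}
\item Given an instance $I$, enumerate an unweighted instance $I'$ over $\Gamma$ of degree at most $d$ with $\sdp(I')\ge\sdp(I)-\delta$.
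\item Given $I$ and an assignment $y$ for $I'$, enumerate an assignment $x$ for $I$ with $\val_I(x)\ge\val_{I'}(y)-\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first remove the weights. Let $I$ have $m$ constraints with normalized weights $w_C$, and let $L=\lceil3m/\delta\rceil$. Form $I_1$ by taking $\lfloor Lw_C\rfloor$ copies of each $C$. More than $L-m$ copies are taken in all, so the new normalized weights satisfy $w_C\ge(1-m/L)w'_C$. The two weightings are therefore within total variation distance $\delta/3$, and the value of any assignment or SDP solution changes by at most $\delta/3$.

Choose $\gamma>0$ with $k\gamma\sqrt{2q}\le\delta/3$, and take $D$ from Proposition~\ref{prop:expander}. If a variable $v$ occurs in $m_v\ge1$ constraints of $I_1$, create $\lceil\sqrt{m_v}\rceil^2\le2m_v$ clones of it, and place the expander on them. Assign distinct clones $o(C,v)$ to the constraints $C$ that contain $v$. For each constraint $C$ of $I_1$, with scope $(v_1,\dots,v_r)$, and each $(i_1,\dots,i_k)\in[D]^k$, put into $I'$ the constraint that applies $P_C$ to the clones $z_1,\dots,z_r$, where $z_j$ is the $i_j$th neighbour of $o(C,v_j)$.

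By regularity, each clone lies in at most $d=D^k$ constraints. Giving each clone the vectors of its variable shows that $\sdp(I')\ge\sdp(I_1)$. This proves the first part.

For the second, extend $y$ by the label $1$ to unused clones. Let $\pi_v$ be the distribution of $y$ on a random clone of $v$, and $\pi_{C,v}$ its distribution on a random neighbour of $o(C,v)$. Then $\val_{I'}(y)$ is the average, over the constraints $C$ of $I_1$, of the expectation of $P_C$ when each variable $v$ of $C$ is drawn independently from $\pi_{C,v}$. Apply Proposition~\ref{prop:expander} to the indicator vector of each label minus its mean, and sum over the labels. This gives the first inequality below, and the second follows by Cauchy--Schwarz:
\[
 \sum_{C\ni v}\|\pi_{C,v}-\pi_v\|^2\le2\gamma^2m_v,\qquad
 \sum_{C\ni v}\|\pi_{C,v}-\pi_v\|_1\le\gamma\sqrt{2q}\,m_v .
\]
The total variation distance between two product distributions is at most the sum of the distances between their factors. So drawing each variable $v$ from $\pi_v$, $k$-wise independently, gives expected value at least $\val_{I'}(y)-\delta/3$ on $I_1$.

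Choose $\ell$ with $kq2^{-\ell}\le\delta/3$, and replace each $\pi_v$ by a distribution whose probabilities are multiples of $2^{-\ell}$, at total variation distance at most $q2^{-\ell}$. This loses at most another $\delta/3$, and the sampling can now be done with Proposition~\ref{prop:hash}. We try all seeds and output the best assignment, giving label $1$ to variables absent from $I_1$. Returning from $I_1$ to $I$ loses the last $\delta/3$.
\end{proof}

Combining the last two lemmas gives our main result.

\begin{theorem}\label{thm:main}
Fix a constraint language $\Gamma$ and $\eps>0$. Given any instance $I$ over $\Gamma$, one can deterministically enumerate an assignment $x$ with
\[
 \val_I(x)\ge S_\Gamma(\sdp(I)-\eps)-\eps ,
\]
in $n^{O(1)}$ time and $O(\log n)$ bits of space.
\end{theorem}
\begin{proof}
By monotonicity of $S_\Gamma$, we may assume that $\eps\le1$ is rational. Construct $I'$ by Lemma~\ref{lem:degree} with $\delta=\eps/2$, apply Lemma~\ref{lem:round} to $I'$ with parameter $\eps/2$, and translate the assignment back. Its value is at least $S_\Gamma(\sdp(I')-\eps/2)-\eps\ge S_\Gamma(\sdp(I)-\eps)-\eps$. The space bound follows from Proposition~\ref{prop:compose}.
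\end{proof}

\subsection{Approximation ratios and gap problems}
\begin{corollary}\label{cor:ratio}
For every $\Gamma$ and $\eps>0$, the ratio $\rho_\Gamma-\eps$ is achievable in logarithmic space. If the Unique Games Conjecture holds and $\mathsf P\ne\mathsf{NP}$, the ratio $\rho_\Gamma+\eps$ is not achievable in polynomial time.
\end{corollary}
\begin{proof}
Let $\kappa>0$ be the least mean of a function in $\Gamma$. A uniformly random assignment shows that $\opt(I)\ge\kappa$. Theorem~\ref{thm:main} with parameter $\eps\kappa/2$ gives value at least $\rho_\Gamma\sdp(I)-\eps\kappa\ge(\rho_\Gamma-\eps)\opt(I)$. For the second statement, apply Proposition~\ref{prop:hard} with $J$ and $0<\delta<\sdp(J)$ chosen so that $(\opt(J)+\delta)/(\sdp(J)-\delta)<\rho_\Gamma+\eps$.
\end{proof}

\begin{corollary}\label{cor:gap}
Fix $\Gamma$ and rationals $s<c$, and consider the problem of distinguishing $\opt(I)\ge c$ from $\opt(I)\le s$. If $s<S_\Gamma(c-\delta)$ for some $\delta>0$, the problem is in $\mathsf L$. If $s>S_\Gamma(c+\delta)$ for some $\delta>0$, it is $\mathsf{NP}$-hard under the Unique Games Conjecture.
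\end{corollary}
\begin{proof}
In the first case, use Theorem~\ref{thm:main} with $\eps<\min\{\delta,S_\Gamma(c-\delta)-s\}$, and accept if the assignment has value above $s$. In the second, some $J$ has $\sdp(J)\ge c+\delta$ and $\opt(J)<s$, and Proposition~\ref{prop:hard} applies.
\end{proof}

\begin{corollary}\label{cor:examples}
The following ratios are achievable in logarithmic space on weighted instances: $0.878$ for \prob{Max Cut}, $0.874$ for \prob{Max DiCut}, $0.940$ for \prob{Max 2-SAT}, and $7/8-\eps$ for \prob{Max 3-SAT}, for every fixed $\eps>0$.
\end{corollary}
\begin{proof}
For \prob{Max Cut}, a solution of the basic SDP gives unit vectors $z_v=b_{v,1}-b_{v,2}$ with $\Pr_{\mu_C}[x_u\ne x_v]=(1-\ip{z_u}{z_v})/2$ on each edge $C=uv$. Hyperplane rounding~\cite{GW95} then shows that $\rho_\Gamma>0.8785$. The standard relaxations of the other three problems are likewise implied, constraint by constraint, by the basic SDP. Their published analyses give $\rho_\Gamma>0.8744$ for \prob{Max DiCut}~\cite{BHPZ23}, $\rho_\Gamma>0.9401$ for \prob{Max 2-SAT}~\cite{LLZ02,BHZ24}, and $\rho_\Gamma\ge7/8$ for \prob{Max 3-SAT}~\cite{KZ97,Zwi02}. Now apply Corollary~\ref{cor:ratio}.
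\end{proof}

Finally, let $\rho_k$ be the integrality ratio for clauses of at most $k$ literals, and let $\rho_{\mathrm{SAT}}=\inf_k\rho_k$. The linear relaxation of~\cite{GW94} shows that $\rho_{\mathrm{SAT}}\ge3/4$. Under the hypotheses of Corollary~\ref{cor:ratio}, no constant ratio above $\rho_{\mathrm{SAT}}$ is achievable for \prob{Max SAT} in polynomial time.

\begin{corollary}\label{cor:sat}
For every fixed $\eps>0$, weighted \prob{Max SAT} with clauses of any length can be approximated to within $\rho_{\mathrm{SAT}}-\eps$ in logarithmic space.
\end{corollary}
\begin{proof}
Remove repeated literals, empty clauses and tautologies. Let $\delta\le\min\{\eps,1\}/2$ be a power of $1/2$, and call a clause \emph{short} if it has at most $\delta^{-2}$ literals. Corollary~\ref{cor:ratio} gives a $(\rho_{\mathrm{SAT}}-\delta)$-approximate assignment for the short clauses. Extend it arbitrarily, and flip each variable with probability $\delta$, pairwise independently.

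A satisfied short clause stays satisfied with probability at least $1-\delta$. In a long clause, the number of true literals has mean at least $1/\delta$ and variance at most its mean, so it is zero with probability at most $\delta$. The expected satisfied weight is thus at least $(1-\delta)(\rho_{\mathrm{SAT}}-\delta)\ge\rho_{\mathrm{SAT}}-\eps$ times the optimum. We try all seeds and keep the best.
\end{proof}

\section{Conclusion}
We showed that a staggered greedy procedure can stand in for an SDP solver, and that as a result every maximum CSP has a logarithmic-space approximation algorithm matching its basic SDP up to any fixed $\eps$.

We made no attempt to control the dependence on $\eps$, and the polynomial running times have very large exponents. Our error is also additive, so the method gives no multiplicative guarantee for minimization problems such as \prob{Min UnCut}, whose optimum may be a vanishing fraction of the total weight. Matching the polynomial-time ratios for such problems, and for problems with global constraints such as \prob{Max Bisection}, remains open in logarithmic space.

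\end{document}
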